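\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[top=3cm,bottom=3cm,outer=3cm,inner=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\ddc{i\partial\bar\partial}
\def\ric{\mathrm{Ric}}
\def\tr{\operatorname{tr}}
\def\heat{\square}
\def\MA{\mathcal{M}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}
\title[Fiberwise K\"ahler-Ricci flows]{Fiberwise K\"ahler-Ricci flows on weakly pseudoconvex families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi:X\to S$ be a holomorphic submersion such that $X$ has a smooth plurisubharmonic exhaustion locally over $S$, and let $\omega$ be a closed semi-positive $(1,1)$-form on $X$.
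Suppose that on each fiber the K\"ahler-Ricci flow from $\omega$ has a solution which is complete for $t>0$.
We prove that the induced current $\omega(t)$ on $X$ is positive.
Nothing is assumed about the curvature of the solutions or their dependence on the base point.
Along the way, we prove that on any complex manifold a complete K\"ahler-Ricci flow is determined by its initial value, and that on any bounded pseudoconvex domain such a flow exists for all time.
As a corollary, complete K\"ahler-Einstein metrics of negative curvature vary plurisubharmonically in every such family.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:X\to S$ be a surjective holomorphic submersion, with base of dimension $m\ge1$ and fibers $X_y:=\pi^{-1}(y)$ of dimension $n\ge1$.
We call $\pi$ a \emph{weakly pseudoconvex family} if every point of $S$ has a neighborhood $U$ such that $\pi^{-1}(U)$ carries a smooth plurisubharmonic exhaustion function.
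Examples are proper submersions, submersions with Stein total space, and pseudoconvex domains in $\CC^n\times\CC^m$ with the second projection.
The fibers need not be connected or diffeomorphic to one another.

Given a $d$-closed smooth semi-positive $(1,1)$-form $\omega$ on $X$, consider on each fiber the K\"ahler-Ricci flow
\begin{equation}\label{E:KRF}
\frac{\partial}{\partial t}\omega_y(t)=-\ric(\omega_y(t)),\qquad \omega_y(0)=\omega|_{X_y}.
\end{equation}
A solution is called \emph{complete} if $\omega_y(t)$ is a complete K\"ahler metric for every $t>0$.
The initial value may be incomplete or degenerate (see Definition \ref{D:solution}).
Fix a smooth relative volume form $\mu$ on $X$, let $\Theta_\mu=\ddc\log\mu$ be the corresponding curvature form of $K_{X/S}$, and put $\theta_t:=\omega+t\Theta_\mu$.
A family of solutions of \eqref{E:KRF} defines
\begin{equation}\label{E:total}
\varphi(t)|_{X_y}:=\int_0^t\log\frac{\omega_y(\tau)^n}{\mu}\,d\tau,\qquad
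\omega(t):=\theta_t+\ddc\varphi(t)\quad\text{on }X.
\end{equation}
This is the \emph{fiberwise K\"ahler-Ricci flow}, and it does not depend on $\mu$.
The normalized flow of \cite{Choi_Yoo} is $e^{-(n+1)t}\omega\big((e^{(n+1)t}-1)/(n+1)\big)$, so the normalization has no effect on positivity.
In general $\varphi(t)$ is not continuous along the base.
For a closed smooth form $\gamma$, we write $\omega(t)\ge\gamma$ if $\varphi(t)$ itself, without any modification on a null set, is $(\theta_t-\gamma)$-plurisubharmonic.
The Euclidean form $\ddc|w|^2$ of any $\CC^k$ is denoted by $\omega_E$.

\begin{theorem}\label{T:Main}
Let $\pi:X\to S$ be a weakly pseudoconvex family, and suppose that \eqref{E:KRF} has a complete solution for $0\le t<T$ on every fiber. Then the following hold for $0<t<T$.
\begin{itemize}
\item[(i)] $\omega(t)\ge0$. More generally, if $F:X\to\CC^k$ is holomorphic and $\omega\ge F^*\omega_E$, then $\omega(t)\ge F^*\omega_E$.
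\item[(ii)] If $\varphi$ is smooth on $X\times[0,T)$ and $\omega$ is positive definite at some point of each component of each fiber, then $\omega(t)$ is a K\"ahler form on $X$.
\end{itemize}
\end{theorem}

There is no choice involved in the solutions, by the following result.

\begin{theorem}\label{T:Unique}
On any complex manifold, the potential of a complete K\"ahler-Ricci flow dominates every subsolution, in the sense of Definition \ref{D:solution}.
In particular, two complete K\"ahler-Ricci flows with the same initial value coincide as long as both exist.
\end{theorem}

For families of bounded domains the existence hypothesis is automatic, and pseudoconvexity is also necessary.

\begin{theorem}\label{T:Domain}
Let $D\subset\CC^n\times\CC^m$ be a bounded domain with pseudoconvex fibers $D_y$, $y\in S:=\pi(D)$, and let $\omega$ be a $d$-closed smooth semi-positive $(1,1)$-form on $D$.
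\begin{itemize}
\item[(i)] On every fiber, \eqref{E:KRF} has a unique complete solution for all $t\ge0$. As $t\to\infty$, $\omega_y(t)/t$ converges in $C^\infty_{loc}$ to the complete K\"ahler-Einstein metric.
\item[(ii)] Suppose that $D$ is a weakly pseudoconvex family. Then $\omega(t)\ge0$ for all $t>0$. If $\omega$ is positive definite at some point of a component $M$ of a fiber, then for each $t>0$ every point of $M$ has a neighborhood in $D$ on which $\omega(t)\ge\kappa\,\pi^*\omega_E$ for some $\kappa>0$.
\item[(iii)] Conversely, suppose that $\omega=\ddc u_0$ with $u_0$ bounded below, and that $\operatorname{dist}(z,\partial D_s)\to0$ whenever $(z,s)$ tends to a point of $\partial D\cap\pi^{-1}(S)$. If $\omega(t)\ge0$ for one $t>0$, then $D$ is a weakly pseudoconvex family.
\end{itemize}
\end{theorem}

The distance condition in (iii) holds if $\partial D$ is smooth over $S$ and transversal to the fibers.
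The inequality in (ii) is a positive lower bound for the geodesic curvature, so $\omega(t)$ is positive definite wherever it is smooth near $M$.
We do not prove that $\omega(t)$ dominates a K\"ahler form near its non-smooth points under this one-point hypothesis. It does so if $\omega\ge\epsilon\omega_E$, by Theorem \ref{T:Main}(i).

Taking $\omega=0$ in Theorem \ref{T:Main}, we obtain the following.

\begin{corollary}\label{C:KE}
Suppose that every fiber of a weakly pseudoconvex family carries a complete K\"ahler metric $\omega^{KE}_y$ with $\ric(\omega^{KE}_y)=-\omega^{KE}_y$.
Then the volume forms $(\omega_y^{KE})^n$ define a singular metric on $K_{X/S}$ with plurisubharmonic local weights.
\end{corollary}

For compact fibers, the positive variation of K\"ahler-Einstein metrics is due to Schumacher \cite{Schumacher}, and Berman \cite{Berman} introduced the fiberwise flow and proved its positivity.
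The K\"ahler-Einstein case was extended to bounded pseudoconvex domains by Tsuji \cite{Tsuji} and Choi \cite{Choi1,Choi2}.
Dang and T\^o \cite{Dang_To} proved Corollary \ref{C:KE} when the fibers have bounded geometry, locally uniformly in the base.
For the flow on non-compact fibers, the closest result is that of Choi and Yoo \cite{Choi_Yoo}.
They treat smooth families of bounded strongly pseudoconvex domains over a planar base, with $\omega=\ddc(-\log(-r))$ for a defining function $r$.
Semi-positivity of this form makes the family weakly pseudoconvex, so their main theorem is a special case of Theorem \ref{T:Main}(ii).

In complex dimension one, uniqueness of complete flows from a smooth metric is Topping's theorem \cite{Topping}.
In higher dimensions, Huang and Peng proved uniqueness without bounds on the solutions in two situations.
In \cite{HP1}, the initial metric is dominated by a complete reference metric with Ricci curvature bounded below, and a uniform positivity condition holds.
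In \cite{HP2}, it is complete with lower bounds on Ricci curvature and injectivity radius.
Theorem \ref{T:Unique} has no such hypotheses. Unlike \cite{HP2}, however, it only compares flows which are K\"ahler for a fixed complex structure.
Ge, Lin and Shen \cite{GLS} constructed complete flows on strongly pseudoconvex domains, and in the presence of a suitable background metric of bounded curvature (see also \cite{HLT}).
They left open both uniqueness and the case of general pseudoconvex domains.
\medskip

The proofs in \cite{Berman,Choi_Yoo} apply a maximum principle to the geodesic curvature, which requires smooth dependence on the base point and control at infinity.
We use instead the ordinary K\"ahler-Ricci flow on the \emph{total space}, starting from $\omega+\Lambda\pi^*\omega_E$.
The parabolic Schwarz lemma keeps this flow above $\Lambda\pi^*\omega_E$, so the difference is semi-positive.
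We show that the difference converges to the fiberwise flow as $\Lambda\to\infty$.
The limit is identified by a comparison principle, which also gives Theorem \ref{T:Unique}.
As in \cite{HP1}, we combine a quadratic differential inequality for potentials with Chen's localization argument \cite{Chen}.
The new point is that averaging a subsolution in time produces such an inequality without any reference metric.
\medskip

Throughout, a dot denotes $\partial/\partial t$. We write $\Delta=g^{\bar\beta\alpha}\partial_\alpha\partial_{\bar\beta}$ for the Laplacian of the evolving metric, $\heat:=\partial_t-\Delta$, and $x_+:=\max\{x,0\}$. The constants $c,C>0$ may change from line to line.

\section{Preliminaries}

In this section, we fix the notion of a solution, quote two results on the flow, and prove a maximum principle which needs only completeness.

\subsection{Parabolic Monge-Amp\`ere equation and K\"ahler-Ricci flow}

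Let $M$ be a complex manifold of dimension $n$ with a volume form $\mu$ and a $d$-closed smooth real $(1,1)$-form $\omega$. Put $\theta_t=\omega+t\Theta_\mu$.

\begin{definition}\label{D:solution}
Let $\varphi$ be continuous on $M\times[0,T)$ and smooth for $t>0$, with $\omega(t):=\theta_t+\ddc\varphi>0$ for $t>0$.
It is a \emph{solution} with initial value $\omega$ if
\begin{equation}\label{E:MA}
\dot\varphi=\log\frac{\omega(t)^n}{\mu},\qquad\varphi(\cdot,0)=0,
\end{equation}
and a \emph{subsolution} if both equalities are replaced by $\le$.
A solution is \emph{complete} if $\omega(t)$ is complete on each component of $M$ for every $t>0$.
\end{definition}

The metrics of a solution satisfy the K\"ahler-Ricci flow and tend to $\omega$ as currents when $t\to0$. This is the meaning of \eqref{E:KRF}.
Every K\"ahler-Ricci flow which is smooth up to a K\"ahler initial metric is of this form, with $\varphi$ given by \eqref{E:total}.

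In the next theorem, $\ric(g)=-\ddc\log\det g$ is the Chern-Ricci form.

\begin{theorem}[Lee-Tam, Theorem 1.3 in \cite{Lee_Tam}]\label{T:LT}
Let $g_0$ be a complete Hermitian metric on a connected non-compact manifold, whose Chern curvature, torsion and $\bar\partial$ of the torsion are bounded.
Assume that some smooth function comparable to the distance from a point has bounded gradient and complex Hessian.
If
$$g_0-T_1\ric(g_0)+\ddc u\ge c\,g_0$$
for a bounded smooth $u$ and some $c>0$, then for every $T_0<T_1$ the flow $\dot g=-\ric(g)$, $g(0)=g_0$, has a smooth solution on $[0,T_0]$ which is uniformly equivalent to $g_0$.
\end{theorem}

\begin{theorem}[Sherman-Weinkove \cite{SW}]\label{T:SW}
Suppose that a K\"ahler-Ricci flow on $B\times[0,T_0]$, with $B\subset\CC^n$ a ball, satisfies $K^{-1}\omega_E\le\omega(t)\le K\omega_E$.
On a smaller ball and for $t\ge t_0>0$, each derivative of $\omega(t)$ is bounded in terms of $K$, $t_0$, $T_0$ and the balls.
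The bounds hold up to $t=0$ if they may also depend on the derivatives of $\omega(0)$.
\end{theorem}

\subsection{Parabolic maximum principle}

The following lemma is a variant of Chen's argument \cite{Chen}; compare Proposition 2.1 in \cite{HP1}.

\begin{lemma}\label{L:Max}
Let $\omega(t)$, $t_0\le t\le t_1$, be a smooth K\"ahler-Ricci flow of complete metrics on $M$, and let $a>0$, $A\ge0$.
Let $\psi:M\times[t_0,t_1]\to[-\infty,\infty)$ be upper semicontinuous.
Suppose that $\heat p\le-a(p-A)_+^2$ at every point with $t_0<t<t_1$ at which a smooth function $p$ touches $\psi$ from above. Then for $t_0<t<t_1$,
$$
\psi(\cdot,t)\le\min\Big\{A+\frac1{a(t-t_0)},\ \sup_M\psi_+(\cdot,t_0)\Big\}.
$$
\end{lemma}

\begin{proof}
We may assume that $M$ is connected. Fix $x_0\in M$ and let $d(x,t)$ be the $\omega(t)$-distance from $x_0$.
The metrics are complete and depend continuously on $t$ on compact sets, so $d$ is continuous and proper on $M\times[t_0,t_1]$.
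In particular, the Ricci curvature is bounded on $\{d\le1\}$.
By Perelman's estimate \cite[Lemma 8.3(a)]{Perelman}, $\heat d\ge-C$ on $\{d>1\}$ in the sense of smooth upper barriers.
Compose $d$ with a smooth non-decreasing function which vanishes on $[0,2]$ and has slope one near infinity.
This gives a proper function $\varrho\ge0$ with $\varrho(x_0,t)=0$, $|\nabla\varrho|\le C$ and $\heat\varrho\ge-C$ in the same sense.
For $R\ge1$, the function $b:=(1-\varrho/R)^{-2}-1$ on $\{\varrho<R\}$ therefore satisfies
$$\heat b\ge-CR^{-1}(1+b)^2.$$

Let $h(t)$ be either of the two asserted bounds, assumed finite. In both cases
$$\dot h+a(h+b-A)_+^2\ge a(b-A)_+^2.$$
Let $\eta>0$, and suppose that $\psi-h-b-\eta/(t_1-t)$ is positive somewhere.
It then has a positive maximum at a point with $\varrho<R$ and $t_0<t<t_1$. Applying the hypothesis there, we get
$$
\frac{\eta}{(t_1-t_0)^2}\le\frac CR(1+b)^2-a(b-A)_+^2\le\frac{2C(1+A)^2}R
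$$
if $R\ge2C/a$. This is impossible for large $R$.
Hence $\psi(x_0,t)\le h(t)+\eta/(t_1-t)$, and we let $\eta\to0$.
\end{proof}

\begin{corollary}\label{C:concave}
Every complete solution satisfies $\ddot\varphi\le n/t$ and $t\dot\varphi\le\varphi+nt$.
\end{corollary}

\begin{proof}
The function $\ddot\varphi$ is minus the scalar curvature, so $\heat\ddot\varphi=-|\ric|^2\le-\ddot\varphi^2/n$.
Lemma \ref{L:Max} with $t_0\to0$ gives the first inequality, which is Chen's estimate \cite{Chen}.
Thus $\dot\varphi(t)\le\dot\varphi(\tau)+n\log(t/\tau)$ for $\tau<t$. Integrating over $0<\tau<t$ gives the second.
\end{proof}

\section{Fiberwise K\"ahler-Ricci flow}

In this section, we compare a complete flow on one fiber with approximate subsolutions on the total space. We then construct complete flows on bounded pseudoconvex domains.

\subsection{Approximation of the fiberwise equation}

Let $\pi:X\to S$ be a holomorphic submersion over a ball $S\subset\CC^m$ with coordinate $s$. Here we allow $m=0$.
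Put $N:=n+m$ and $\omega_S:=\pi^*\omega_E$. For $\Lambda\ge1$ and a real $(1,1)$-form $\chi$, define
$$
\nu_\Lambda:=\binom Nn\Lambda^m\,\mu\wedge\omega_S^m,\qquad
\MA_\Lambda(\chi):=\frac{(\chi+\Lambda\omega_S)^N}{\nu_\Lambda}.
$$
Note that $\Theta_{\nu_\Lambda}=\Theta_\mu$. Write $\chi_v$ for the restriction of $\chi$ to the fibers. The binomial formula gives
\begin{equation}\label{E:binomial}
\MA_\Lambda(\chi)=\frac{\chi_v^n}{\mu}+\sum_{k=1}^m\Lambda^{-k}a_k(\chi),
\end{equation}
where the $a_k(\chi)$ are polynomials in $\chi$ which are non-negative when $\chi\ge0$.

\begin{definition}\label{D:admissible}
Let $Y_j\subset X$ be open sets such that each compact subset of $X$ lies in $Y_j$ for large $j$.
A sequence $V_j\in C^\infty(Y_j\times[0,T_0])$ is \emph{admissible} if there are numbers $1\le\Lambda_j\to\infty$ and smooth real $(1,1)$-forms $\alpha_j$ such that:
\begin{itemize}
\item[(a)] $\alpha_j\to0$ and $V_j(\cdot,0)_+\to0$ locally uniformly;
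\item[(b)] $\chi_j:=\theta_t+\alpha_j+\ddc V_j$ satisfies $\chi_j+\Lambda_j\omega_S>0$ and $\dot V_j\le\log\MA_{\Lambda_j}(\chi_j)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{L:local}
Let $B=\{|w|<1\}\Subset Y_j$ be a coordinate ball and $b:=-\log(1-|w|^2)$. If $V_j$ satisfies {\rm(b)}, then
$$V_j\le\sup_BV_j(\cdot,0)+t\big((N+1)b+C\big)\quad\text{on }B\times[0,T_0].$$
The constant $C$ depends only on $T_0$, on $\mu$ and $\omega_S$ in the chart, and on a bound for $\omega+\alpha_j$ on $B$.
In particular, admissible sequences are locally uniformly bounded above.
\end{lemma}

\begin{proof}
For $0<\eta\le1$, the function $V_j-\eta b-t((N+1)b+C)$ attains its maximum.
If this happens at $t>0$, then $\chi_j\le C'\ddc b$ at that point. By \eqref{E:binomial} and $\det(b_{\alpha\bar\beta})=e^{(N+1)b}$,
$$(N+1)b+C\le\dot V_j\le\log\MA_1(C'\ddc b)\le(N+1)b+C''.$$
This is false for $C>C''$. So the maximum is at $t=0$, and we let $\eta\to0$.
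\end{proof}

\subsection{Comparison principle}

For $1<\lambda<2$, put $\epsilon:=2(1-1/\lambda)$ and consider the probability measure
$$
P:=(1-\epsilon)\,\delta_\lambda+\frac\epsilon\lambda\,d\sigma|_{[0,\lambda]},
$$
where $\delta_\lambda$ is the Dirac mass at $\lambda$. Its mean is $1$.
For a function or form $V$ depending on time, define its \emph{time average} by
$$\widehat V(t):=\int V(\sigma t)\,dP(\sigma).$$
Since $\theta_t$ is affine in $t$, we have $\widehat\theta_t=\theta_t$.

\begin{proposition}\label{P:Comparison}
Let $\varphi$ be a complete solution on $X_y\times[0,T)$ with initial value $\omega|_{X_y}$, and let $V_j$ be admissible on $[0,T_0]$ with $T_0<T$.
Then for $x\in X_y$ and $0<t<T_0/\lambda$,
$$
\limsup_{j\to\infty,\ X\ni x'\to x}\widehat V_j(x',t)\le\varphi(x,t)+Nt\log\lambda .
$$
\end{proposition}

\begin{proof}
\emph{Step 1: Two inequalities for the average.}
Put $g_j:=\chi_j+\Lambda_j\omega_S$ and $\nu_j:=\nu_{\Lambda_j}$, so that $\widehat g_j=\theta_t+\alpha_j+\Lambda_j\omega_S+\ddc\widehat V_j$.
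We use that $\log\det$ is concave and increasing on positive forms.
Since $\sigma\,dP$ is a probability measure and $\widehat g_j(t)\ge\lambda^{-1}\int g_j(\sigma t)\,\sigma\,dP$, we have
$$
\log\frac{\widehat g_j^{\,N}}{\nu_j}\ge\int\dot V_j(\sigma t)\,\sigma\,dP-N\log\lambda=\partial_t\widehat V_j-N\log\lambda .
$$
Next, $k(\sigma):=P([\sigma,\lambda])\le1$ is a probability density on $[0,\lambda]$, and $dP\ge(\epsilon/\lambda)\,k\,d\sigma$.
With $C_\lambda:=N\log(\lambda/\epsilon)$, it follows that
$$
\log\frac{\widehat g_j^{\,N}}{\nu_j}\ge\int_0^\lambda\dot V_j(\sigma t)\,k(\sigma)\,d\sigma-C_\lambda=\frac{\widehat V_j(t)-V_j(0)}t-C_\lambda .
$$
Thus $W_j:=\widehat V_j-Nt\log\lambda$ satisfies
\begin{equation}\label{E:two}
\log\frac{\widehat g_j^{\,N}}{\nu_j}\ge\max\Big\{\dot W_j,\ \frac{W_j-V_j(0)}t-C_\lambda\Big\}.
\end{equation}

\emph{Step 2: Passage to the fiber.}
For $x\in X_y$ and $0<t<T_0/\lambda$, let $u(x,t)$ be the upper limit of $W_j(x',t')$ as $j\to\infty$ and $(x',t')\to(x,t)$ in $X\times\mathbb R$.
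It is upper semicontinuous, and $u<\infty$ by Lemma \ref{L:local}.
We claim that if a smooth function $q$ touches $u$ from above at a point $Q$, then at $Q$
\begin{equation}\label{E:viscosity}
\chi:=\theta_t|_{X_y}+\ddc q\ge0,\qquad \log\frac{\chi^n}\mu\ge\max\Big\{\dot q,\ \frac qt-C_\lambda\Big\}.
\end{equation}
Adding a term of fourth order, we may assume that the contact is strict.
Take local coordinates $(z,s)$ with $y=0$, and extend $q$ independently of $s$.
Along a subsequence there are points $Q_j'\to Q$ with $W_j(Q_j')\to q(Q)$.
Choose $L_j\to\infty$ so slowly that $L_j|s(Q_j')|^2\to0$ and $L_j/\Lambda_j\to0$.
Let $Q_j$ maximize $W_j-q-L_j|s|^2$ on a small fixed compact neighborhood of $Q$.
The maximum is at least $-o(1)$ and the $W_j$ are bounded above, so $s(Q_j)\to0$.
By strictness of the contact, $Q_j\to Q$ and $W_j(Q_j)\to q(Q)$. At $Q_j$ we have
$$
\dot W_j=\dot q,\qquad 0<\widehat g_j\le\theta_t+\alpha_j+\ddc q+(\Lambda_j+L_j)\omega_S.
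$$
Restricting to the fibers and letting $j\to\infty$ gives $\chi\ge0$.
By \eqref{E:binomial}, the upper limit of $\widehat g_j^{\,N}/\nu_j$ at $Q_j$ is at most $\chi^n/\mu$.
Now \eqref{E:viscosity} follows from \eqref{E:two} and condition (a).

\emph{Step 3: The quadratic inequality.}
Let $\Delta$ be the Laplacian of the complete flow $\omega_y(t)$, and let $p$ touch $\psi:=u-\varphi$ from above.
Apply \eqref{E:viscosity} to $q=p+\varphi$, and define $\xi$ by
$$e^\xi=\frac1n\tr_{\omega_y(t)}\chi=1+\frac1n\Delta p.$$
Put $C_1:=C_\lambda+n$. The arithmetic-geometric mean inequality and Corollary \ref{C:concave} give
$$
n\xi\ge\log\frac{\chi^n}\mu-\dot\varphi\ge\max\Big\{\dot p,\ \frac pt-C_1\Big\}.
$$
Therefore
$$
\heat p\le-n(e^\xi-1-\xi)\le-\frac n2\xi_+^2\le-\frac1{2n}\Big(\frac pt-C_1\Big)_+^2.
$$
So Lemma \ref{L:Max} applies on every interval $[t_0,t_1]\subset(0,T_0/\lambda)$, with $a=1/(2nt_1^2)$ and $A=C_1t_1$.
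Its first bound on $[t_0,3t_0]$ gives $\psi(\cdot,2t_0)\le(3C_1+18n)t_0$.
Its second bound extends this inequality to all later times.
Letting $t_0\to0$, we obtain $u\le\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Unique}]
Let $\varphi$ be a complete solution and $V$ a subsolution on $M\times[0,T)$, and let $T_0<T$.
For large $j$, the functions $V_j(t):=V(t+1/j)$ form an admissible sequence with $m=0$ and $\alpha_j=\Theta_\mu/j$.
Proposition \ref{P:Comparison} gives $\widehat V\le\varphi+nt\log\lambda$.
Letting $\lambda\to1$ and $T_0\to T$, we get $V\le\varphi$.
Two complete solutions thus dominate each other.
\end{proof}

\subsection{Existence on bounded pseudoconvex domains}

We follow the plan used by Mok and Yau \cite{Mok_Yau} for K\"ahler-Einstein metrics: the volume form blows up at the boundary, and a gradient estimate turns this into completeness.
On domains we take $\mu=\omega_E^n$, so that $\theta_t=\omega$ and $\dot\varphi=\log\det(g_{\alpha\bar\beta})$.

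\begin{proposition}\label{P:Existence}
Let $\Omega\subset\{|z|<R\}\subset\CC^n$ be a pseudoconvex open set, $\delta:=\operatorname{dist}(\cdot,\partial\Omega)$, and $\omega$ a $d$-closed smooth semi-positive $(1,1)$-form on $\Omega$.
There is a complete solution on $\Omega\times[0,\infty)$ with initial value $\omega$, and
\begin{equation}\label{E:lower}
\omega(t)\ge R^{-2}t\,\omega_E,\qquad \dot\varphi\ge n\log t+\log(1+1/\delta)-C_R,
\end{equation}
where $C_R$ depends only on $R$. For every ball $B\Subset\Omega$,
\begin{equation}\label{E:upper}
\dot\varphi\le C\quad\text{on }\tfrac12B\times(0,T_0],
\end{equation}
where $C$ depends only on $n$, $T_0$, the radius of $B$ and $\sup_B|\omega|$.
Moreover, $\omega(t)/t$ converges in $C^\infty_{loc}$ to the complete K\"ahler-Einstein metric.
\end{proposition}

\begin{proof}
Exhaust $\Omega$ by smoothly bounded sets $\Omega_j=\{r_j<0\}\Subset\Omega$, where $r_j$ is a strictly plurisubharmonic defining function. Put $\ell_j:=-\log(-r_j)$.
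By \cite[Section 1]{Cheng_Yau}, $\ddc\ell_j$ is complete with bounded geometry of all orders, and $\ell_j$ has bounded gradient and grows like the distance from a point.
Moreover, $\log\det((\ell_j)_{\alpha\bar\beta})-(n+1)\ell_j$ is smooth on $\ov\Omega_j$, and smooth data on $\ov\Omega_j$ have bounded derivatives in the charts of bounded geometry.

Choose $\epsilon_j>0$ such that $\omega_j:=\omega+\epsilon_j\ddc\ell_j\to\omega$ in $C^\infty_{loc}$.
Then $\omega_j$ also has bounded geometry, and $-\ric(\omega_j)=(n+1)\ddc\ell_j+\ddc G_j$ with $G_j$ bounded.
Theorem \ref{T:LT} with $u=-T_1G_j$ gives a complete solution $\varphi_j$ on $\Omega_j\times[0,j]$ with initial value $\omega_j$, whose metrics $g=g_j(t)$ are uniformly equivalent to $\omega_j$.
By Theorem \ref{T:SW}, $\dot\varphi_j-(n+1)\ell_j$ is bounded with bounded gradient.
Using $\ell_j$ as a barrier, we may apply the maximum principle to bounded functions, also in the presence of a bounded drift term.

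\emph{Estimates for $\varphi_j$.}
We have $\heat\tr_g\omega_E\le0$ and $\heat|z|^2=-\tr_g\omega_E$. Hence $t\tr_g\omega_E+|z|^2\le R^2$, which gives the first inequality of \eqref{E:lower}.
The bound \eqref{E:upper} follows from Lemma \ref{L:local} and Corollary \ref{C:concave}.

For the second inequality of \eqref{E:lower}, put $\Phi(x):=\log(1+e^x)$ and
$$v:=\Phi(-\log\delta)+|z|^2=\log(1+1/\delta)+|z|^2.$$
Fix $t>0$. The function $\dot\varphi_j-v$ tends to $+\infty$ at $\partial\Omega_j$, so it has a minimum value $c_0$ at some $z_0$.
Then $q:=\Phi^{-1}(\dot\varphi_j-c_0-|z|^2)$ touches the plurisubharmonic function $-\log\delta$ from above at $z_0$. Hence $\ddc q\ge0$ at $z_0$.
The function $q$ also touches $-\log|z-z_1|$ from above, where $z_1\in\partial\Omega$ is nearest to $z_0$. Hence the Euclidean norm of $\partial q$ at $z_0$ is $1/(2\delta)$.
Since $\Phi''(-\log\delta)=\delta/(1+\delta)^2$, we obtain at $z_0$
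$$
\ddc\dot\varphi_j>0,\qquad\det\big((\dot\varphi_j)_{\alpha\bar\beta}\big)\ge1+\frac1{4\delta(1+\delta)^2}\ge e^{v-C_R}.
$$
By Corollary \ref{C:concave} and the arithmetic-geometric mean inequality,
$$n/t\ge\ddot\varphi_j=\Delta\dot\varphi_j\ge n\,e^{-(c_0+C_R)/n}.$$
So $c_0\ge n\log t-C_R$, as required.

\emph{Gradient estimate.}
Fix $t_0>0$. For $t\ge t_0$, the function $f:=\dot\varphi_j-n\log t_0+C_R+1$ satisfies
$$f\ge1+\log(1+1/\delta),\qquad\heat f=0,\qquad\Delta f\le n/t_0.$$
Put $G:=\log f$ and $H:=|\partial G|_g^2$, which is bounded. Then $\heat G=H$ and $\Delta G\le n/t_0-H$. The Bochner formula gives
\begin{align*}
\heat H&=2\operatorname{Re}\langle\partial H,\partial G\rangle-|\nabla\nabla G|^2-|\nabla\ov\nabla G|^2\\
&\le2\operatorname{Re}\langle\partial H,\partial G\rangle-\frac1n\Big(H-\frac n{t_0}\Big)_+^2 .
\end{align*}
Therefore $H\le n/t_0+n/(t-t_0)$.

\emph{The limit.}
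The bounds \eqref{E:lower} and \eqref{E:upper} make $g_j$ locally uniformly equivalent to $\omega_E$ for $t>0$. They also give $|\varphi_j|\le Ct(1+|\log t|)$ locally.
By Theorem \ref{T:SW}, a subsequence converges to a solution $\varphi$ on $\Omega\times[0,\infty)$ satisfying all the estimates above.
At time $2t_0$, the limit of $G$ is an exhaustion function of $\Omega$ with bounded gradient. So $\varphi$ is complete.

Finally, for $k\ge1$, $\varphi(kt)/k-nt\log k$ is a complete solution with initial value $\omega/k$ and metrics $\omega(kt)/k$.
By Theorem \ref{T:Unique}, it is the solution just constructed for $\omega/k$, so it satisfies our estimates uniformly in $k$.
Every subsequential limit as $k\to\infty$ is thus a complete solution with initial value $0$.
By Theorem \ref{T:Unique} again, its metrics are $t\omega^{KE}$, where $\omega^{KE}$ is the complete K\"ahler-Einstein metric of \cite{Cheng_Yau,Mok_Yau}. Taking $t=1$ finishes the proof.
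\end{proof}

\section{K\"ahler-Ricci flow on the total space}

In this section, we construct flows on weakly pseudoconvex sublevel sets for which the Schwarz lemma holds. They will provide the admissible sequence.

\begin{proposition}\label{P:Total}
Let $r$ be a smooth plurisubharmonic function on a complex manifold $X$ of dimension $N$. Assume that $Y:=\{r<0\}$ is relatively compact, has no compact component, and that $dr\ne0$ on $\partial Y$.
Let $\nu$ be a volume form and $\vartheta$ a $d$-closed smooth real $(1,1)$-form such that
$$\vartheta>0,\qquad\vartheta+T_1\Theta_\nu+\ddc f>0\qquad\text{on }\ov Y$$
for some smooth function $f$. Then for $0<T_0<T_1$ and $\kappa>0$, there is $V\in C^\infty(Y\times[0,T_0])$ with
$$
g(t):=\vartheta+t\Theta_\nu+\ddc V>0,\qquad\dot V=\log\frac{g^N}\nu,\qquad V(0)=\frac\kappa{|r|},
$$
and $V\ge\kappa/|r|-Ct$.
Moreover, $g(t)\ge F^*\omega_E$ for every holomorphic map $F:X\to\CC^k$ with $\vartheta\ge F^*\omega_E$ on $Y$.
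\end{proposition}

The proof occupies the rest of this section.

\subsection{Construction of the reference form}

Replacing $\nu$ by $e^{f/T_1}\nu$ changes $V$ by $tf/T_1$. So we may assume that
$$\vartheta_t:=\vartheta+t\Theta_\nu\ge c\,\vartheta\quad\text{on }\ov Y\times[0,T_1].$$
After rescaling $r$ and $\kappa$, the plurisubharmonic function $\ell:=-\log(-r)$ satisfies $\ell\ge1$. Then $e^\ell=1/|r|$ and $\ddc e^\ell\ge\ddc\ell\ge0$.

As in \cite{Lee_Tam}, we obtain bounded geometry by giving up the K\"ahler condition near the boundary.
Let $\zeta:[0,\infty)\to[0,1]$ be smooth, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For small $\epsilon>0$ put
$$
\gamma:=\zeta(|r|/\epsilon)\,r^{-4}\vartheta,\qquad h_t:=\vartheta_t+\kappa\,\ddc e^\ell+\gamma .
$$
Unless indicated by a subscript, constants are independent of $\epsilon$.
We have $c\,\vartheta\le h_t\le Ce^{4\ell}\vartheta$. The derivatives of $\gamma$ of order at most two, measured with $\vartheta$, are $O(e^{6\ell})$.

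The form $r^4h_0$ extends to a smooth Hermitian metric on $\ov Y$.
Rescaling coordinate balls of radius comparable to $r^2$ shows that $h_0$ is complete with bounded geometry of all orders.
The function $e^\ell$ is comparable to the $h_0$-distance and has bounded gradient and complex Hessian.
Also $\log(h_0^N/\nu)=4N\ell+G$ with $G\in C^\infty(\ov Y)$, so that
$$h_0-T_1\ric(h_0)-T_1\ddc G\ge h_{T_1}\ge c\,h_0.$$
Theorem \ref{T:LT}, applied on the finitely many components of $Y$, gives Hermitian metrics
$$g=h_t+\ddc U,\qquad\dot U=\log\frac{g^N}\nu,\qquad U(0)=0,$$
for $0\le t\le T_0$, with $C_\epsilon^{-1}h_0\le g\le C_\epsilon h_0$. In particular $|\dot U-4N\ell|\le C_\epsilon$.

\subsection{A priori estimates}

We first show that
\begin{equation}\label{E:C0}
-Ct\le U\le Ct\ell,\qquad|\dot U|\le C\ell .
\end{equation}
For $0<\eta\le1$, the function $U-(4Nt+\eta)\ell-Ct$ tends to $-\infty$ at $\partial Y$.
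At a maximum with $t>0$ we would have $g\le C'e^{4\ell}\vartheta$, hence $4N\ell+C\le\dot U\le4N\ell+C''$.
This is false for large $C$, and the upper bound for $U$ follows.

For $a\in\{0,T_1\}$, a direct computation gives
$$\heat\big((a-t)\dot U+U+Nt\big)=\tr_gh_a\ge\kappa\,\Delta e^\ell.$$
Add $\eta e^\ell$ with $0<\eta\le\kappa$ to make the function in parentheses tend to $+\infty$ at $\partial Y$. Applying the minimum principle and letting $\eta\to0$, we get
$$t\dot U\le U+Nt,\qquad(T_1-t)\dot U+U\ge-C.$$
Integrating the second inequality gives $U\ge-Ct$. The two inequalities then give the bounds for $\dot U$.

Next we show that
\begin{equation}\label{E:C2}
e^{-C\ell}\vartheta\le g\le e^{C\ell}\vartheta .
\end{equation}
This is the second order estimate of Aubin and Yau, in the Hermitian form of \cite{TW} and with the auxiliary term of \cite{Phong_Sturm}. We keep track of the growth in $\ell$.
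Put $\tau:=\tr_\vartheta g$ and $E:=Ce^{6\ell}$.
Work at a point in normal coordinates for $\vartheta$ in which $g$ is diagonal.
Since $g-\gamma$ is closed,
$$
|\partial_k\partial_{\bar k}g_{i\bar i}-\partial_i\partial_{\bar i}g_{k\bar k}|\le E,\qquad
\partial_i\tau=\sum_j\partial_jg_{i\bar j}+Z_i\quad\text{with }|Z_i|\le E .
$$
Let $C_0$ depend only on the curvature of $\vartheta$. From $\dot g=\ddc\log\det g$ and the Cauchy-Schwarz inequality,
\begin{align*}
\heat\tau&\le(C_0\tau+NE)\tr_g\vartheta-\sum_{i,j,k}g^{i\bar i}g^{j\bar j}|\partial_kg_{i\bar j}|^2\\
&\le(C_0\tau+NE)\tr_g\vartheta-\tau^{-1}|\partial\tau-Z|_g^2 .
\end{align*}
Consequently
\begin{equation}\label{E:logtrace}
\heat\log\tau\le\Big(C_0+\frac{NE}\tau\Big)\tr_g\vartheta+\frac{2E}\tau(\tr_g\vartheta)^{1/2}\,|\partial\log\tau|_g .
\end{equation}
By \eqref{E:C0}, for a suitable constant $C_1$ the function $u:=U+\kappa\ell+C_1$ satisfies $1+\kappa\ell\le u\le C\ell$ and
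$$\heat u=\dot U-N+\tr_g(h_t-\kappa\,\ddc\ell)\ge c\tr_g\vartheta-C\ell .$$
Consider $H:=\log\tau-Au+1/u$, where $A>4/\kappa$ is a large constant independent of $\epsilon$.
Then $H\to-\infty$ at $\partial Y$, and $H\le C$ at $t=0$.
Suppose that $H$ has its maximum at a point with $t>0$ and $H\ge1$.
There $\tau\ge e^{Au}$ and $|\partial\log\tau|_g\le(A+1)|\partial u|_g$. The last term of \eqref{E:logtrace} is therefore at most
$$\frac{2|\partial u|_g^2}{u^3}+\frac{(A+1)^2u^3E^2}{2\tau^2}\tr_g\vartheta .$$
Since $E\le Ce^{6u/\kappa}$ and $u\ge1$, for large $A$ we have
$$\frac{NE}\tau+\frac{(A+1)^2u^3E^2}{2\tau^2}\le1.$$
Using $\heat(1/u)=-u^{-2}\heat u-2u^{-3}|\partial u|_g^2$, we obtain
$$0\le\heat H\le(C_0+1-Ac)\tr_g\vartheta+(A+1)C\ell .$$
If $Ac\ge C_0+2$, then $\tr_g\vartheta\le(A+1)C\ell$ at this point. Hence
$$\tau\le C(\tr_g\vartheta)^{N-1}e^{\dot U}\le C_A\,\ell^{N-1}e^{C_2\ell},$$
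where $C_2$ comes from \eqref{E:C0} and does not depend on $A$.
Taking $A\kappa>C_2+1$, we conclude that $H\le C$ in all cases.
Thus $\tau\le e^{C\ell}$, and together with $\dot U\ge-C\ell$ this proves \eqref{E:C2}.

On each compact subset of $Y$ we have $\gamma=0$ for small $\epsilon$, so $g$ is there a K\"ahler-Ricci flow with a fixed initial metric.
By \eqref{E:C0}, \eqref{E:C2} and Theorem \ref{T:SW}, $U$ converges in $C^\infty_{loc}(Y\times[0,T_0])$ along a sequence $\epsilon\to0$.
Define $V$ to be the limit plus $\kappa e^\ell$. It solves the required equation, satisfies $V\ge\kappa e^\ell-Ct$, and its metrics satisfy \eqref{E:C2}.

\subsection{Parabolic Schwarz lemma}

Let $\vartheta\ge F^*\omega_E$, and put $F_a:=\sum a_iF_i$ for a unit vector $a\in\CC^k$.
By duality, $g\ge F^*\omega_E$ if and only if $|\partial F_a|_g\le1$ for all such $a$. This holds at $t=0$.
The Chern-Lu computation with flat target (cf. \cite{Song_Tian}) gives $\heat\log|\partial F_a|_g^2\le0$ wherever $\partial F_a\ne0$. On the other hand,
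$$\heat V=\log\frac{g^N}\nu+\tr_g\vartheta_t-N\ge\log\frac{\vartheta_t^N}\nu\ge-C.$$
So for a large constant $C$, we have $\heat(V+Ct)>0$ and $V+Ct\ge\kappa e^\ell$.
By \eqref{E:C2}, $\log|\partial F_a|^2_g\le C\ell$. Hence for every $\eta>0$,
$$\log|\partial F_a|_g^2-\eta(V+Ct)\to-\infty\quad\text{at }\partial Y,$$
and the maximum principle shows that this function is non-positive.
Letting $\eta\to0$ completes the proof of Proposition \ref{P:Total}. \qed

\section{Positivity of fiberwise K\"ahler-Ricci flows}

In this section, we combine Propositions \ref{P:Comparison} and \ref{P:Total} to prove the remaining results of the introduction.

\subsection{Proof of Theorem \ref{T:Main}}

The assertions are local over the base. So we may assume that $S$ is the unit ball and that $X$ has a smooth plurisubharmonic exhaustion $\rho$. Indeed, after shrinking to a coordinate ball it suffices to add $-\log(1-|s|^2)$ to the given exhaustion.
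Let $c_j\to\infty$ be regular values of $\rho$, and put $Y_j:=\{\rho<c_j\}$. These sets have no compact component, because $\pi$ is open.
Fix $0<T_0<T_1<T$, and let $F$ be as in (i). The case $F=0$ gives $\omega(t)\ge0$.

\emph{Step 1: An admissible sequence.}
For $y\in S$, extend $\varphi(T_1)|_{X_y}$ to a smooth function $f_y$ on $X$.
By compactness of $\ov Y_j$, the form $\theta_{T_1}+\ddc f_y$ is positive along the fibers at all points of $\ov Y_j$ over some neighborhood of $y$.
Patching finitely many $f_y$ with a partition of unity on $S$, we get a smooth $f$ such that $\theta_{T_1}+\ddc f$ is positive along the fibers on all of $\ov Y_j$.
Hence for some $\Lambda_j\ge j$,
$$\beta_j:=\theta_{T_1}+\ddc f+\Lambda_j\omega_S>0\quad\text{on }\ov Y_j.$$
Let $\alpha_j$ be a positive multiple of $\beta_j$, so small that $\alpha_j\to0$ locally uniformly.
Apply Proposition \ref{P:Total} with
$$r=\rho-c_j,\qquad\vartheta=\omega+\alpha_j+\Lambda_j\omega_S,\qquad\nu=\nu_{\Lambda_j},\qquad\kappa=1/j.$$
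The resulting functions $V_j$ are admissible, with equality in condition (b).
Since $\vartheta$ dominates the pull-back of $\omega_E$ by the map $(F,\sqrt{\Lambda_j}\,s)$, the proposition also gives
\begin{equation}\label{E:psh}
\chi_j=\theta_t+\alpha_j+\ddc V_j\ge F^*\omega_E\ge0 .
\end{equation}

\emph{Step 2: $V_j\ge\varphi$ on $Y_j\times[0,T_0]$.}
By \eqref{E:psh} and \eqref{E:binomial}, $\dot V_j\ge\log((\chi_j)_v^n/\mu)$.
Fix $y\in S$ and $\eta>0$. On $Y_j\cap X_y$, the function $V_j-\varphi+\eta t$ tends to $+\infty$ at the boundary and is positive at $t=0$.
At a minimum with $t>0$ we would have $(\chi_j)_v\ge\omega_y(t)$, and so $\dot V_j\ge\dot\varphi$. This contradicts $\dot V_j-\dot\varphi+\eta\le0$.
The claim follows as $\eta\to0$.

\emph{Step 3: The limit.}
Put $\theta_t':=\theta_t-F^*\omega_E$. For $1<\lambda<2$ and $0<t<T_0/\lambda$, define
$$u_\lambda(t):=\lim_{k\to\infty}\Big(\sup_{j\ge k}\widehat V_j(t)\Big)^*,$$
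where $*$ denotes upper semicontinuous regularization.
By \eqref{E:psh} and Lemma \ref{L:local}, this function is $\theta'_t$-plurisubharmonic, with local upper bounds independent of $\lambda$.
Step 2 and Proposition \ref{P:Comparison}, applied on every fiber, give
$$\widehat\varphi(t)\le u_\lambda(t)\le\varphi(t)+Nt\log\lambda\quad\text{on }X.$$
By Corollary \ref{C:concave}, $\varphi(t)/t-n\log t$ is non-increasing in $t$.
Thus $\varphi(\sigma t)\ge(\sigma/\lambda)\varphi(\lambda t)+n\sigma t\log(\sigma/\lambda)$ for $0<\sigma\le\lambda$.
Since $\int\sigma\log\sigma\,dP\ge0$ by Jensen's inequality, it follows that
$$\widehat\varphi(t)\ge\varphi(\lambda t)/\lambda-nt\log\lambda.$$
Now fix $0<t<T_0$ and put $v_\lambda:=\lambda u_\lambda(t/\lambda)+nt\log\lambda$.
This function is $(\theta_t'+(\lambda-1)\theta'_0)$-plurisubharmonic, and
$$\varphi(t)\le v_\lambda\le\lambda\varphi(t/\lambda)+(N+n)t\log\lambda .$$
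Hence $\varphi(t)=\inf_\lambda v_\lambda=\lim_{\lambda\to1}v_\lambda$ at every point of $X$.
The first equality shows that $\varphi(t)$ is upper semicontinuous.
The second, with Fatou's lemma, gives the sub-mean value inequality after adding a local potential of $\theta_t'$.
So $\varphi(t)$ is $\theta'_t$-plurisubharmonic. As $T_0<T$ is arbitrary, (i) is proved.

For (ii), we may restrict to the preimage of a disc in $S$ and assume $m=1$.
Then $\omega(t)$ is positive exactly where its geodesic curvature $c=g_{s\bar s}-g_{s\bar\beta}g^{\bar\beta\alpha}g_{\alpha\bar s}$ is positive, where $g$ is a local potential of $\omega(t)$.
Berman's equation is a local identity (\cite{Berman}, \cite[Theorem 4.2]{Choi_Yoo}). In our normalization it reads $\heat c=\|\bar\partial v\|^2\ge0$ on each fiber, with $v$ the horizontal lift of $\partial/\partial s$.
By (i), $c\ge0$. On each component of a fiber, $c>0$ at some point for all small $t>0$. The strong maximum principle gives $c>0$ for all $t>0$. \qed

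\begin{proof}[Proof of Corollary \ref{C:KE}]
The flows $t\omega_y^{KE}$ are complete solutions with initial value $0$. Their potential is $\varphi=t\log((\omega^{KE}_y)^n/\mu)+n(t\log t-t)$. Apply Theorem \ref{T:Main}(i) at $t=1$.
\end{proof}

\begin{remark}
Completeness cannot be dropped from Theorem \ref{T:Main}.
On the unit bidisc, $\omega=\ddc(e^{-|s|^2}|z|^2+K|s|^2)$ is K\"ahler for large $K$ and flat on the fibers.
The stationary flows give $\omega(t)=\omega-t\,i\,ds\wedge d\bar s$, which is not semi-positive for large $t$.
\end{remark}

\subsection{Proof of Theorem \ref{T:Domain}}

Part (i) follows from Proposition \ref{P:Existence} and Theorem \ref{T:Unique}. The first assertion of (ii) then follows from Theorem \ref{T:Main}.

For the second assertion of (ii), let $\omega$ be positive definite at $(z_0,y_0)\in M$. Fix $(z_1,y_0)\in M$ and $t_1>0$.
Choose balls $B\ni z_0$ and $U\ni y_0$ with $\omega>0$ on $\ov B\times\ov U\subset D$. Choose $\zeta\in C_c^\infty(B\times U)$ with $\zeta\ge0$ and $\zeta=1$ near $(z_0,y_0)$.
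For a fixed small $\epsilon>0$, the forms
$$\omega^a:=\omega-\epsilon\,\ddc(\zeta|s-a|^2),\qquad a\in U,$$
are semi-positive. Let $\varphi^a$ be the potential of the fiberwise flow from $\omega^a$, and put $u^a:=\varphi^a-\epsilon\zeta|s-a|^2$.
By Theorem \ref{T:Main}, $u^a(t)$ is $\omega$-plurisubharmonic on $D$.
On each fiber, $u^a$ is a subsolution for the initial value $\omega$. Theorem \ref{T:Unique} gives
$$\phi:=\varphi-u^a\ge0,\qquad\phi=0\ \text{ on }D_a.$$

We now work on a fiber $D_y$ with $y$ near $y_0$, using the heat operator of $\omega_y(t)$. All constants are independent of $y$ and $a$.
Concavity of $\log\det$ gives $\heat\phi\ge0$.
The function $w:=\varphi+nt-t\dot\varphi$ satisfies $\heat w=\tr_{\omega_y(t)}\omega$.
By Corollary \ref{C:concave}, \eqref{E:lower} and \eqref{E:upper}, we have $0\le w\le Ct(1+|\log t|)$ on $\ov B\times(0,t_1]$.
Choose $K>0$ with $K\omega+\ddc\zeta\ge0$, so that $\heat(\zeta-Kw)\le0$. The maximum principle on $\ov B\times[0,t_1]$ yields
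$$\phi\ge\epsilon|y-a|^2(\zeta-Kw).$$
Hence $\phi\ge\frac\epsilon2|y-a|^2$ near $z_0$ for $0\le t\le t_0$, with a fixed $t_0\in(0,t_1)$.

Take a connected open set $G\Subset M$ containing $z_0$ and $z_1$.
By \eqref{E:lower} and \eqref{E:upper}, $\heat$ is uniformly parabolic on $G\times[t_0/2,t_1]$, uniformly for $y$ near $y_0$.
The weak Harnack inequality for non-negative supersolutions \cite{KS} gives $\kappa>0$ such that $\phi(t_1)\ge\kappa|y-a|^2$ near $z_1$.
Since $\phi=0$ on $D_a$, we have on a neighborhood of $(z_1,y_0)$ in $D$
$$
\varphi(t_1)-\kappa|s|^2=\sup_{a\in U}\Big(u^a(t_1)+\kappa\big(|s-a|^2-|s|^2\big)\Big).
$$
Each function on the right is $\omega$-plurisubharmonic, and the left side is upper semicontinuous.
So the left side is $\omega$-plurisubharmonic, which proves (ii).

For (iii), integrating \eqref{E:lower} gives
$$\varphi(z,s,t)\ge t\log\big(1+1/\operatorname{dist}(z,\partial D_s)\big)-C(t).$$
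By assumption, $u_0+\varphi(t)$ is therefore plurisubharmonic, bounded below, and tends to $+\infty$ at $\partial D\cap\pi^{-1}(S)$.
For a ball $U\Subset S$, adding a non-negative plurisubharmonic exhaustion of $U$ produces a plurisubharmonic exhaustion of $D\cap\pi^{-1}(U)$.
This open set is thus pseudoconvex, and so it has a smooth plurisubharmonic exhaustion. \qed

\end{document}
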